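\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cc}{\mathfrak c}
\newcommand{\LL}{\mathcal L}
\newcommand{\s}{\sigma}
\newcommand{\ee}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\ls}{\langle}
\newcommand{\rs}{\rangle}
\newcommand{\df}{\,\mathrm d}

\begin{document}
\title{Depth profiles and the hydrodynamic limit of condensing\\ zero range processes from arbitrary initial data}
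\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the hydrodynamic limit of the symmetric nearest neighbour zero range process on the $d$-dimensional torus when the jump rate has a finite positive limit, as in the condensing model of Evans. No monotonicity, entropy or subcriticality assumption is made. The empirical density converges to the unique solution of the saturated filtration equation $\pd_t\pi=\Delta\Phi(\pi^{ac})$ for every initial measure if $d=1$, and for uniformly integrable initial occupation numbers if $d\ge2$. For general initial states in $d\ge 2$ this equation is false. The limit then depends on one further macroscopic datum, the depth profile, which exists along a subsequence of any sequence of configurations of bounded density. The limit is the unique solution of an explicit Stefan type problem determined by this profile. Isolated clusters of order $N^2$ particles ($N^2/\log N$ if $d=2$) evaporate at finite speed, and larger ones are frozen. These results identify the generalized Young measure solutions of Loulakis and Stamatakis and give a necessary and sufficient condition for the replacement lemma.
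\end{abstract}

\tableofcontents

\section{Introduction}

In a symmetric zero range process (ZRP) on the discrete torus $\T_N^d$, a site holding $k$ particles sends one of them to each neighbour at rate $g(k)$. For rates such as $g(k)=1+b/k$, $b>2$, the product equilibria have densities at most a critical value $\rho_c<\infty$, and any further mass condenses \cite{Evans,GSS}. The mean jump rate $\Phi(\rho)$ is then constant for $\rho\geq\rho_c$. Under diffusive scaling one expects the empirical density to follow the saturated filtration equation
\begin{equation}\label{SF}
\pd_t\pi=\Delta\Phi(\pi^{ac}),
\end{equation}
where $\pi=\pi^{ac}\df u+\pi^\perp$ is the Lebesgue decomposition. The classical methods \cite{KL} do not give this. The process is not attractive, its critical equilibrium has no exponential moments, and the equation is degenerate.

Stamatakis \cite{Sta} proved \eqref{SF} by the relative entropy method for local equilibria with a smooth, strictly subcritical profile; see \cite{DSZ} for two species. For general initial states of entropy $O(N^d)$, Loulakis and Stamatakis \cite{LS} showed that limit points solve the equation in the sense of generalized Young measures. They also proved one inequality of the replacement lemma, and obtained \eqref{SF} conditionally on a two-blocks estimate. The Young measure was not identified, and convergence was left open. To our knowledge these remain the strongest results on the problem. Hydrodynamic limits with condensation are known for attractive one-dimensional systems with slow sites \cite{BMRS,SX}, and the formation of the condensate has been described on a fixed finite set of sites \cite{BJL,BCL}.

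In this article we obtain the limit for all initial data and in all dimensions, for every rate $g$ with a finite positive limit. The answer has three parts.
\begin{itemize}
\item Equation \eqref{SF} and the full replacement lemma hold for every initial state if $d=1$. In any dimension they hold if the initial occupation numbers are uniformly integrable. Supercritical profiles are allowed.
\item If $d\ge2$, equation \eqref{SF} can fail under the hypotheses of \cite{LS}, even for smooth subcritical profiles. The initial density does not determine the limit.
\item What is missing is a measure $\q$ on $\T^d\times[0,\infty]$, which assigns a \emph{depth} $s$ to each portion of the initial mass. Let $\s$ be the local fugacity, normalised to have critical value $1$, and let $w_t=\int_0^t(1-\s)$. A fraction $(1-w_t/s)_+$ of the mass of depth $s>0$ is still condensed at time $t$. This rule closes the equation, and the closed equation has a unique solution.
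\end{itemize}

The proof does not use a two-blocks estimate. We compare the ZRP in $H^{-1}$ with the ordinary differential equation $\pd_t\rho=\Delta_N\Phi(\rho)$, started from the \emph{microscopic} configuration. The $H^{-1}$ method goes back to Chang and Yau \cite{CY} and Funaki and Spohn \cite{FS}, and Gravner and Quastel \cite{GQ} used it for a Stefan problem arising from an attractive ZRP. In our setting the essential new ingredient is a maximum principle: at every site and from every configuration, the expected jump rate averaged over a long microscopic time is at most the critical fugacity, up to a small error. Its proof relies on the free energy argument of Holley \cite{Hol}.

The remaining analysis is deterministic, and $w$ is the transformation of Duvaut \cite{Duv}. The appearance of a capacitary term in a limit of obstacle problems is familiar from \cite{CM,DL}, and from Ostwald ripening \cite{NO}. Measure-valued solutions of \eqref{SF} are studied in \cite{FLST,PST}. In particular, \cite{PST} shows for equations of this type that mass on sets of zero capacity does not move.

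\paragraph{Plan of the paper:} Section~\ref{Prel} introduces the process, the depth profile and the limiting equation. The results are stated in Section~\ref{Main}. In Section~\ref{Depth} we construct depth profiles and compute them in the main cases. The dynamical statements are proved in Section~\ref{Proofs}. The appendix lists the facts on capacity that we use.

\section{Preliminaries}\label{Prel}
\subsection{Zero Range Processes}
Throughout, $g\colon\Z_+\to[0,\infty)$ vanishes only at $0$ and has a limit $\ph_c\in(0,\infty)$. After a change of the time unit we may assume
\begin{equation}\label{G}
\lim_{k\to\infty}g(k)=1.
\end{equation}
This covers $g(k)=1+b/k^\gamma$ for all $b\geq0$ and $\gamma>0$. The ZRP $(\eta_t)$ on $\Z_+^{\T_N^d}$ has generator $N^2\LL$, where
\[
\LL F(\eta)=\sum_x\sum_{y\sim x}g(\eta(x))\{F(\eta-\delta_x+\delta_y)-F(\eta)\}.
\]
The same formula defines $\LL$ on cylinder functions over $\Z^d$. Configurations on the torus are extended periodically, and $\tau_x$ denotes translation.

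Let $g!(k)=g(1)\cdots g(k)$ and $Z(\ph)=\sum_k\ph^k/g!(k)$. This series has radius of convergence $1$. When $Z(\ph)<\infty$, we write $\nu_\ph$ for the law $\ph^k/(Z(\ph)g!(k))$ on $\Z_+$ and also for its products. Its mean is $R(\ph)$, and we set $\rho_c=R(1)=\lim_{\ph\uparrow1}R(\ph)\in(0,\infty]$. Let $\Phi$ be the inverse of $R$ on $[0,\rho_c)$, with $\Phi=1$ on $[\rho_c,\infty)$.

The following facts are standard \cite[Section 2.3]{KL}, \cite[Section 2.1]{LS}. If $\rho_c<\infty$, then $Z(1)<\infty$. The laws $\nu_\ph$ increase stochastically with $\ph$. The function $\Phi$ is nondecreasing and Lipschitz, with constant $L$ say, and it tends to $1$ at infinity. Finally,
\begin{equation}\label{GC}
R(\Phi(r))=r\wedge\rho_c,\qquad \nu_\ph(g)=\ph,\qquad\sum_k(k-1)g(k)\nu_\ph(k)=\ph R(\ph).
\end{equation}

\subsection{The empirical density and the lattice equation}
For functions on $\T_N^d$ we put
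\[
\ls f,h\rs=N^{-d}\sum_xf(x)h(x),\qquad\Delta_Nf(x)=N^2\sum_{y\sim x}(f(y)-f(x)).
\]
We write $\|f\|^2=\ls f,f\rs$ and $\|\nabla_Nf\|^2=\ls f,-\Delta_Nf\rs$. If $\ls f,1\rs=0$, we write $\|f\|_{-1}^2=\ls f,(-\Delta_N)^{-1}f\rs$. Functions $G$ on $\T^d$ are sampled at the points $x/N$, so the empirical density is the measure $G\mapsto\ls G,\eta_t\rs$.

Weak convergence of lattice functions to a measure refers to this pairing. Convergence in $L^2$ refers to the step functions $u\mapsto f([Nu])$. Recall that a sequence with $\|f\|+\|\nabla_Nf\|$ bounded is relatively compact in $L^2$, and that its limit points lie in $H^1=H^1(\T^d)$ and obey the same bounds.

For a cylinder map $\Psi$, let $\Psi^\ell$ be the average of $\tau_y\Psi$ over the cube of radius $\ell$. The block density $\eta^\ell(x)$ is defined likewise. We call $\Psi$ \emph{sublinear} if, for some finite set $J$ and every $\delta>0$, it is a bounded cylinder map plus a term of modulus at most $\delta\sum_{x\in J}\eta(x)$.

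To a configuration $\eta$ we associate the solution $\rho=\rho^\eta$ of the \emph{lattice equation}
\begin{equation}\label{LE}
\pd_t\rho_t=\Delta_N\Phi(\rho_t),\qquad\rho_0=\eta.
\end{equation}
This is a Lipschitz system which preserves nonnegativity and total mass.

\subsection{The initial distributions}
Given $\eta$, an integer $\lambda\geq1$ and $a>0$, let $y_{\lambda,a}$ be the largest function $y$ on $\T_N^d$ such that
\begin{equation}\label{Obs}
y\le a,\qquad(\lambda-\Delta_N)y\le\eta.
\end{equation}
Put $\rr_{\lambda,a}=\eta-(\lambda-\Delta_N)y_{\lambda,a}$. Thus $\rr_{\lambda,a}$ is the part of $\eta$ that has to be removed to bring the potential $(\lambda-\Delta_N)^{-1}\eta$ down to the level $a$. This potential has range $\lambda^{-1/2}$. Letting $\lambda\to\infty$ after $N\to\infty$ therefore retains only the clustering of $\eta$ below the macroscopic scale.

Let $\q$ be a finite measure on $\T^d\times[0,\infty]$ with first marginal $\mu_0$ and disintegration $(q_u)$. For $a\geq0$ define
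\begin{equation}\label{theta}
\theta(u,a)=\int_{(0,\infty]}\Big(1-\frac as\Big)_+q_u(\mathrm ds),\qquad\kappa_a=\theta(\cdot,a)\,\mu_0 .
\end{equation}
The function $\theta(u,\cdot)$ is continuous and nonincreasing, and $\kappa_0$ is the mass of positive depth.

\begin{definition}
Initial distributions $\{\mu_0^N\}$ are \emph{associated to} $\mu_0$ if $\ls G,\eta\rs\to\mu_0(G)$ in $\mu_0^N$-probability for every $G\in C(\T^d)$. They have \emph{depth profile} $\q$ if, in addition, for all such $G$, all rational $a>0$ and all $\delta>0$,
\[
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\mu_0^N\big\{|\ls G,\rr_{\lambda,a}\rs-\kappa_a(G)|>\delta\big\}=0.
\]
\end{definition}
The same terms apply to deterministic configurations and to subsequences of $N$.

\subsection{The hydrodynamic equation}
A Borel set is \emph{polar} if its $H^1$-capacity is zero. A measure is \emph{diffuse} if it vanishes on polar sets. We write $f^*$ for the precise representative of $f\in H^1$; see the appendix. In dimension one, only the empty set is polar and $f^*$ is continuous.

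We call $\q$ \emph{admissible} if $\q(A\times[0,\infty))=0$ for every polar set $A$. For $0\le w\in H^1$ we put $\kappa[w]=\theta(\cdot,w^*(\cdot))\,\mu_0$.

\begin{definition}\label{Sol}
Fix $T>0$ and an admissible $\q$. Let $(\pi_t)_{t\le T}$ be a weakly continuous curve of finite nonnegative measures, and let $\s\in L^2(0,T;H^1)$ satisfy $0\le\s\le1$. Put $w_t=\int_0^t(1-\s_r)\df r$. The pair $(\pi,\s)$ \emph{solves problem} $(\mathrm P_\q)$ if
\begin{equation}\label{P1}
\pd_t\pi=\Delta\s,\quad\pi_0=\mu_0,\qquad\text{that is,}\qquad\pi_t=\mu_0-\Delta w_t,
\end{equation}
and if, for almost every $t$,
\begin{equation}\label{P2}
\pi_t=R(\s_t)\df u+\kappa[w_t]+m_t,
\end{equation}
where $m_t\geq0$ is a diffuse measure and $\s^*_t=1$ holds $m_t$-almost everywhere.
\end{definition}
The three terms in \eqref{P2} are the fluid, the trapped condensate, and the condensate that coexists with a critical fluid.

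\section{Main Results}\label{Main}
Assumption \eqref{G} is in force, and $d\geq1$ and $T>0$ are arbitrary.

\begin{theorem}[Hydrodynamic limit]\label{HL}
\emph{(a)} Every sequence of configurations with $\sup_N\ls\eta^N,1\rs<\infty$ has a subsequence that has a depth profile.

\noindent\emph{(b)} Suppose that $\{\mu_0^N\}$ has depth profile $\q$. Then $\q$ is admissible and $(\mathrm P_\q)$ has exactly one solution $(\pi,\s)$. For almost every $t$, this solution satisfies $\kappa[w_t]+m_t\le\mu_0$, and $m_t$ is carried by $\{w^*_t=0\}$. For every $G\in C(\T^d)$,
\begin{equation}\label{HL1}
\sup_{t\le T}|\ls G,\eta_t\rs-\pi_t(G)|\longrightarrow0\quad\text{in probability}.
\end{equation}
For every sublinear cylinder map $\Psi$,
\begin{equation}\label{HL2}
\int_0^T\!\!\int_{\T^d}\Big\{\big|\tau_{[Nu]}\Psi^\ell(\eta_t)-\nu_{\s_t(u)}(\Psi)\big|+1\wedge\big|\eta_t^\ell([Nu])-R(\s_t(u))\big|\Big\}\df u\df t\longrightarrow0
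\end{equation}
in probability, as $N\to\infty$ and then $\ell\to\infty$.
\end{theorem}

In particular, the generalized Young measure of \cite[Theorem 3.4]{LS} is deterministic. Its regular part is $\mathrm du\otimes\delta_{R(\s_t(u))}$, and its singular part is $\kappa[w_t]+m_t$.

As in \cite{LS}, we say that the \emph{replacement lemma} holds on $[0,T]$ if the space-time empirical measure of $\tau_x\Psi(\eta_t)$ converges to $\nu_{\Phi(\pi_t^{ac}(u))}(\Psi)\df u\df t$ for every sublinear $\Psi$. By \eqref{HL2} and the choice $\Psi=g(\eta(0))$, this is equivalent to $\s=\Phi(\pi^{ac})$.

\begin{theorem}[The saturated filtration equation]\label{Filt}
Let $\{\mu_0^N\}$ be associated to $\mu_0$. Suppose that $d=1$, or that
\begin{equation}\label{UI}
\lim_{M\to\infty}\limsup_{N\to\infty}\mu_0^N\big\{\ls(\eta-M)_+,1\rs>\delta\big\}=0\quad\text{for all }\delta>0.
\end{equation}
Then the depth profile is $\mu_0\otimes\delta_0$, and the replacement lemma holds. The limit $\pi$ is the unique weakly continuous solution of \eqref{SF} with $\pi_0=\mu_0$ such that $\Phi(\pi^{ac})\in L^2(0,T;H^1)$ and $\Phi(\pi_t^{ac})^*=1$ holds $\pi_t^\perp$-a.e.\ for almost every $t$. If $\mu_0$ is absolutely continuous, then so is $\pi_t$ for almost every $t$.
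\end{theorem}

In higher dimensions the depth of an isolated cluster is its size divided by
\[
b_N:=1\big/(1-\Delta_N)^{-1}(0,0).
\]
We shall see that $b_N\asymp N^2$ if $d\geq3$, and $b_N\asymp N^2/\log N$ if $d=2$.

\begin{theorem}[Depth and cluster size]\label{Clus}
Let $d\geq2$. Suppose that under $\mu_0^N$, for a constant $C$ independent of $N$, we have $\E\ls\eta,1\rs\le C$ and $\E[\eta(x)\eta(y)]\le C\,\E[\eta(x)+\eta(y)]$ for all $x\ne y$. If
\[
N^{-d}\sum_x\eta(x)\,\delta_{(x/N,\;\eta(x)/b_N)}\longrightarrow\q
\]
weakly on $\T^d\times[0,\infty]$ in probability, then $\{\mu_0^N\}$ has depth profile $\q$.
\end{theorem}

The moment conditions hold for product measures with bounded means. They still hold if a condensate of $[\alpha N^d]$ particles is added at one site, as in \cite[Example 2.2]{LS}. For $d\ge2$ such a condensate has infinite depth, so it does not evolve.

\begin{example}\label{Ex}
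Let $d\geq2$ and $0\le f\in C(\T^d)$. Independently at each site $x$, place $n_N$ particles with probability $f(x/N)/n_N$, and none otherwise. Assume that $1\ll n_N\ll N^d$ and $n_N/b_N\to s\in[0,\infty]$. By Chebyshev's inequality and Theorem~\ref{Clus}, the depth profile is $f\df u\otimes\delta_s$. There are three regimes.
\begin{itemize}
\item If $s=0$, the limit solves \eqref{SF} with initial density $f$.
\item If $0<s<\infty$, then $m_t=0$ and $\pi_t=\{\varrho_t+f\,(1-w_t/s)_+\}\df u$, where
\[
\pd_t\varrho=\Delta\Phi(\varrho)+\frac fs\,(1-\Phi(\varrho))\1_{\{w<s\}},\qquad\pd_tw=1-\Phi(\varrho),\qquad\varrho_0=w_0=0.
\]
\item If $s=\infty$, then $\s=0$ and $\pi_t=f\df u$ for all $t$. This violates \eqref{SF} whenever $f$ is subcritical and not constant.
\end{itemize}
All these initial states have entropy $O(N^d)$ relative to $\nu_{1/2}$, because $-\log\nu_{1/2}(\eta)\le CN^d(1+\ls\eta,1\rs)$. They therefore satisfy the hypotheses of \cite{LS}.
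\end{example}

\begin{theorem}[Criterion for the replacement lemma]\label{Repl}
In the setting of Theorem~\ref{HL}(b), the replacement lemma holds on $[0,T]$ if and only if $\kappa_0^{ac}=0$ almost everywhere on $\{w_T>0\}$. If $\mu_0(\T^d)<\rho_c$, it holds for every $T$ if and only if $\kappa_0^{ac}=0$.
\end{theorem}

The probabilistic content of these theorems is the following estimate, which is uniform in the initial configuration.

\begin{theorem}[Comparison with the lattice equation]\label{Comp}
Fix $K<\infty$, and let the suprema below run over all $\eta$ with $\ls\eta,1\rs\le K$. Then
\begin{equation}\label{C1}
\lim_{N\to\infty}\sup_\eta\sup_{t\le T}\E_\eta\|\eta_t-\rho^\eta_t\|_{-1}^2=0.
\end{equation}
Moreover, for every bounded cylinder map $\Psi$, the quantity
\begin{equation}\label{C2}
\sup_\eta\E_\eta\int_0^T\frac1{N^d}\sum_x\Big\{\big|\tau_x\Psi^\ell(\eta_t)-\nu_{\Phi(\rho^\eta_t(x))}(\Psi)\big|+1\wedge\big|\eta_t^\ell(x)-\rho^\eta_t(x)\wedge\rho_c\big|\Big\}\df t
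\end{equation}
tends to zero as $N\to\infty$ and then $\ell\to\infty$.
\end{theorem}

\begin{rem}
The two-blocks estimate for the density is false above $\rho_c$. Start from bounded i.i.d.\ occupation numbers of mean $\bar\rho>\rho_c$. By Theorem~\ref{Filt}, $\pi_t=\bar\rho\df u$ and $\s=1$. Macroscopic blocks then have density $\bar\rho$, whereas microscopic blocks have density $\rho_c$ by \eqref{HL2}.
\end{rem}

\begin{rem}
In \cite{LS} the rate need only be Lipschitz with $g!(k)^{1/k}$ convergent. We do not treat that whole class, and Theorem~\ref{Filt} is false in it, even for $d=1$. Let $g(j^3)=e^{-j}$ for $j\ge1$, and $g(k)=1$ for all other $k\geq1$. Then $g!(k)^{1/k}\to1$. Take the initial state of Example~\ref{Ex} with $n_N=\lceil(d+3)\log N\rceil^3$. The total jump rate is at most $2d/N$, so with high probability no particle moves before time $T$.
\end{rem}

\section{Depth profiles}\label{Depth}
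\subsection{Existence}
The functions satisfying \eqref{Obs} form a closed set which contains $0$, is bounded above, and is stable under pointwise maxima. Hence $y_{\lambda,a}$ exists and is nonnegative.

\begin{lemma}\label{ObsL} Write $y=y_{\lambda,a}$ and $\rr=\rr_{\lambda,a}$.

\noindent\emph{(a)} We have $\rr=0$ on $\{y<a\}$, $0\le\rr\le(\eta-\lambda a)_+$, and $\lambda\|y\|^2+\|\nabla_Ny\|^2\le a\ls\eta,1\rs$.

\noindent\emph{(b)} The function $\rr$ is nonincreasing in $\lambda$.

\noindent\emph{(c)} If $(\lambda-\Delta_N)\phi\geq0$, then $a\mapsto\ls\phi,\rr_{\lambda,a}\rs$ is convex and nonincreasing.
\end{lemma}
\begin{proof}
(a) If $y(x)<a$ and $\rr(x)>0$, we could raise $y(x)$ without violating \eqref{Obs}. Where $y=a$ we have $\rr=\eta-\lambda a+\Delta_Ny\le\eta-\lambda a$. The last bound follows by testing $(\lambda-\Delta_N)y\le\eta$ with $y$.

(b) Let $y',\rr'$ correspond to $\lambda'>\lambda$. Since $y'\geq0$, it satisfies \eqref{Obs} for $\lambda$, and so $y'\le y$. Where $\rr'>0$ we have $y'=y=a$. There $\Delta_Ny'\le\Delta_Ny$, and hence $\rr'\le\rr$.

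(c) The constraints \eqref{Obs} are jointly convex in $(y,a)$. By maximality, $y_{\lambda,a}(x)$ is therefore concave and nondecreasing in $a$. Now use $\ls\phi,\rr\rs=\ls\phi,\eta\rs-\ls(\lambda-\Delta_N)\phi,y\rs$.
\end{proof}

The next proposition contains Theorem~\ref{HL}(a).

\begin{prop}\label{Exist}
Let $\ls\eta^N,1\rs\le K$. Along a subsequence, $\eta^N\to\mu_0$ weakly and, for all $\lambda\in\N$ and all rational $a>0$,
\[
\rr_{\lambda,a}\to\kappa_{\lambda,a}\ \text{ weakly},\qquad y_{\lambda,a}\to\bar y_{\lambda,a}\in H^1\ \text{ in }L^2.
\]
There is an admissible $\q$ with marginal $\mu_0$ such that $\kappa_{\lambda,a}\downarrow\kappa_a$ as $\lambda\uparrow\infty$. Moreover, $\mu_0-\kappa_{\lambda,a}$ is diffuse, and $\inf_\lambda\bar y^*_{\lambda,a}=0$ outside a polar set.
\end{prop}
\begin{proof}
The subsequence exists by Lemma~\ref{ObsL}(a). By part (b), $\kappa_{\lambda,a}$ decreases to a measure $\theta(\cdot,a)\mu_0$ with $0\le\theta\le1$.

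A smooth $\phi>0$ satisfies $(\lambda-\Delta_N)\phi\geq0$ for all large $\lambda$, uniformly in $N$. By part (c), $a\mapsto\int\phi\,\theta(\cdot,a)\df\mu_0$ is convex and nonincreasing on the positive rationals. These countably many inequalities hold for all such $\phi$, so they hold pointwise $\mu_0$-a.e. Thus $\theta(u,\cdot)$ extends to a convex nonincreasing function on $(0,\infty)$. Formula \eqref{theta} then holds with
\[
q_u=\big(1-\theta(u,0+)\big)\delta_0+s\,\pd_s^2\theta(u,\mathrm ds)+\theta(u,\infty)\delta_\infty .
\]

The measure $\mu_0-\kappa_{\lambda,a}=(\lambda-\Delta)\bar y_{\lambda,a}$ belongs to $H^{-1}$, so it is diffuse by (A3). Hence $\kappa_a(A)=\mu_0(A)$ for polar $A$, which means that $\q$ is admissible.

Finally, $\bar y_{\lambda,a}\to0$ weakly in $H^1$ as $\lambda\to\infty$, by Lemma~\ref{ObsL}(a). By Mazur's lemma and (A2), a sequence of convex combinations of the functions $\bar y^*_{\lambda,a}\geq0$ tends to zero outside a polar set. This proves the last claim.
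\end{proof}

\subsection{Computation of the profile}\label{Compute}
Let $U=(\lambda-\Delta_N)^{-1}$. It is a symmetric matrix with nonnegative entries and row sums $1/\lambda$. The eigenvalues $e_N(k)$ of $-\Delta_N$ are indexed by the integer points $k$ of a centred cube of side $N$, and they satisfy $16|k|^2\le e_N(k)\le40|k|^2$. By Fourier expansion,
\begin{equation}\label{Green}
U(x,y)\le U(0,0)=:\gamma_{N,\lambda}=N^{-d}\sum_k\frac1{\lambda+e_N(k)}.
\end{equation}

\paragraph{The profile in Theorem~\ref{Filt}.} Under \eqref{UI}, the bound $\rr_{\lambda,a}\le(\eta-\lambda a)_+$ shows that the depth profile is $\mu_0\otimes\delta_0$. If $d=1$, then \eqref{Green} gives $U\eta\le C\lambda^{-1/2}\ls\eta,1\rs$. For large $\lambda$ this is at most $a$ with high probability, and then $y_{\lambda,a}=U\eta$ and $\rr_{\lambda,a}=0$. So the profile is again $\mu_0\otimes\delta_0$.

\begin{proof}[Proof of Theorem~\ref{Clus}]
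For $d\geq2$ the sum in \eqref{Green} diverges as $N\to\infty$. It follows that $b_N\gamma_{N,\lambda}\to1$ for fixed $\lambda$. Formula \eqref{Green} also gives the stated order of $b_N$.

Write $\gamma=\gamma_{N,\lambda}$, let $U^\circ$ be the off-diagonal part of $U$, and put $\xi=\eta-\rr_{\lambda,a}\in[0,\eta]$. Then $y_{\lambda,a}=\gamma\xi+U^\circ\xi\le a$, with equality wherever $\xi<\eta$. Thus $\xi\le\eta\wedge(a/\gamma)$ everywhere, and $\xi\geq(a/\gamma)(1-U^\circ\eta/a)_+$ wherever $\xi<\eta$. Consequently
\[
0\le\rr_{\lambda,a}-(\eta-a/\gamma)_+=\eta\wedge(a/\gamma)-\xi\le a^{-1}\eta\,U^\circ\eta.
\]
The moment conditions give $\E\ls\eta,U^\circ\eta\rs\le2C^2/\lambda$, so this error is negligible.

The function $(a,s)\mapsto(1-a/s)_+$, with value $0$ at $s=0$, is continuous on $(0,\infty)\times[0,\infty]$. The assumed convergence to $\q$ therefore gives $\ls G,(\eta-a/\gamma)_+\rs\to\kappa_a(G)$ in probability.
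\end{proof}

\section{Proofs}\label{Proofs}
\subsection{Estimates for the lattice equation}
For a solution of \eqref{LE} we write $\s=\Phi(\rho)$ and $w_t=\int_0^t(1-\s)$, so that $\rho_t=\eta-\Delta_Nw_t$.

\begin{lemma}\label{Apr}
Let $\ls\eta,1\rs\le K$ and $t>0$. Then
\begin{equation}\label{En}
\int_0^\infty\|\nabla_N\s_r\|^2\df r\le K,\qquad\|\nabla_N\s_t\|^2\le\frac Kt,\qquad\int_t^\infty\|\pd_r\s_r\|^2\df r\le\frac{LK}{2t}.
\end{equation}
For $M>0$ put $\ee_M=1-\Phi(M)$. There is a function $p_t$ with $0\le p_t\le t\ee_M$ such that
\begin{equation}\label{Kato}
(\rho_t-M)_+\le\eta+\Delta_Np_t,\qquad\ls(\rho_t-M)_+,w_t\rs\le2Kt\ee_M.
\end{equation}
\end{lemma}
\begin{proof}
Let $B(r)=\int_0^r\Phi$, so that $0\le B(r)\le r$. For almost every $t$,
\[
\frac{\mathrm d}{\mathrm dt}\ls B(\rho),1\rs=-\|\nabla_N\s\|^2,\qquad\frac{\mathrm d}{\mathrm dt}\|\nabla_N\s\|^2=-2\ls\pd_t\rho,\pd_t\s\rs\le-\frac2L\|\pd_t\s\|^2.
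\]
These two relations give \eqref{En}.

We shall repeatedly use the discrete Kato inequality
\begin{equation}\label{DK}
\Delta_N(f_+)\geq\Delta_Nf\ \text{ on }\{f\geq0\},\qquad\Delta_N(f_+)\geq0\ \text{ on }\{f\le0\}.
\end{equation}
It gives $\pd_t(\rho-M)_+\le\Delta_N(\s-\Phi(M))_+$. The first part of \eqref{Kato} follows, with $p_t=\int_0^t(\s-\Phi(M))_+$. Since $w\geq0$ and $\Delta_Nw=\eta-\rho\le\eta$, we also obtain
\[
\frac{\mathrm d}{\mathrm dt}\ls(\rho-M)_+,w\rs\le\ls(\rho-M)_+,1-\s\rs+\ls(\s-\Phi(M))_+,\Delta_Nw\rs\le2K\ee_M.\qedhere
\]
\end{proof}

\subsection{Stationary states and a maximum principle}
The first lemma classifies translation invariant stationary states. It makes no moment assumption, and it allows conditioning on an auxiliary field.

\begin{lemma}\label{Stat}
Let $(r,\eta)$ be a random element of $[0,\infty)^{\Z^d}\times\Z_+^{\Z^d}$ with translation invariant law. Suppose that $\E[\LL F(\eta)\,|\,r]=0$ almost surely whenever $F=\1\{\eta|_\Lambda=\xi\}$ with $\Lambda$ finite. Then there is a random $\ph\in[0,1]$ with $Z(\ph)<\infty$ such that, given $(r,\ph)$, the law of $\eta$ is $\nu_\ph$.
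\end{lemma}
\begin{proof}
Condition on $r$. Let $p$ be the law of $\eta$ in a cube $\Lambda$, and put $f(\xi)=p(\xi)\prod_{x\in\Lambda}g!(\xi(x))$. Let $J(\xi,\xi')$ be the mean rate of transitions from $\xi$ to $\xi'$ seen in $\Lambda$. These rates are summable, so the hypothesis gives
\begin{equation}\label{Flow}
\sum_{\xi,\xi'}J(\xi,\xi')\{\psi(\xi')-\psi(\xi)\}=0
\end{equation}
for every bounded $\psi$. We take $\psi=(-n)\vee(\log f\wedge n)$. Then $\psi(\xi')-\psi(\xi)\le f(\xi')/f(\xi)$ whenever $f(\xi)>0$.

Consider a bond joining $x\in\Lambda$ to the complement of $\Lambda$. Its contribution to $J$ is $p(\xi)g(\xi(x))$ for $\xi'=\xi-\delta_x$, and at most $\|g\|_\infty p(\xi)$ for $\xi'=\xi+\delta_x$. In both cases, the product of this contribution with $f(\xi')/f(\xi)$ is at most $Cp(\xi')$. So the boundary bonds contribute at most $C|\pd\Lambda|$ to \eqref{Flow}.

For $x\in\Lambda$ put $j^\Lambda_x(\zeta)=g(\zeta(x)+1)\,p(\zeta+\delta_x)$. This is $f(\zeta+\delta_x)$ times a factor that does not depend on $x$. An interior bond $\{x,y\}$ contributes
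\[
-\sum_\zeta\big(j_x^\Lambda(\zeta)-j_y^\Lambda(\zeta)\big)\big(\psi(\zeta+\delta_x)-\psi(\zeta+\delta_y)\big),
\]
and every term of this sum is nonnegative. Let $n\to\infty$. We use Fatou's lemma, the inequality $(\alpha-\beta)\log(\alpha/\beta)\geq(\alpha-\beta)^2/(\alpha+\beta)$, and the Cauchy--Schwarz inequality with $\sum_\zeta j^\Lambda_x(\zeta)\le\|g\|_\infty$. The result is
\[
\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\|j_x^\Lambda-j_y^\Lambda\|_{\ell^1}^2\le C|\pd\Lambda|.
\]

The norm $\|j_x^\Lambda-j_y^\Lambda\|_{\ell^1}$ increases with $\Lambda$. Fix a cube $A$ and a bond $\{x,y\}$ in it. Take expectations over $r$ and sum over the translates of $A$ contained in $\Lambda$. By translation invariance, $\E\|j_x^A-j_y^A\|^2_{\ell^1}\le C|\pd\Lambda|/|\Lambda|$ for large $\Lambda$. Hence $j^A_x=j^A_y$ almost surely.

It follows that, in every cube, $f$ depends only on the number of particles. So $\eta$ is exchangeable given $r$. By de Finetti's theorem, it is i.i.d.\ given $r$ and its limiting empirical distribution $\alpha$. The identities $j^A_x=j^A_y$ say that
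\[
\E[g(\eta(x))F(\eta-\delta_x)\,|\,r]=\E[g(\eta(y))F(\eta-\delta_y)\,|\,r]
\]
for all bounded measurable $F$. Choosing $F=\1\{\eta(x)=k\}H(\alpha)$, with $H$ arbitrary, gives $g(k+1)\alpha(k+1)=\alpha(g)\alpha(k)$ almost surely. Thus $\alpha=\nu_\ph$ with $\ph=\alpha(g)$. In particular $Z(\ph)<\infty$, which forces $\ph\le1$.
\end{proof}

\begin{prop}[Maximum principle]\label{MP}
For every $\ee>0$ there are $S,N_0<\infty$ such that, for all $N\geq N_0$, all configurations $\eta$ and all sites $x$,
\[
\frac{N^2}S\int_0^{S/N^2}\E_\eta\,g(\eta_t(x))\df t\le1+\ee.
\]
\end{prop}
\begin{proof}
Let $X=(\Z_+\cup\{\infty\})^{\Z^d}$, with $\infty\pm1=\infty$ and $g(\infty)=1$. The space $X$ is compact. By \eqref{G}, $\LL$ maps continuous cylinder functions on $X$ to continuous functions. Let $\mathcal I$ be the set of probability measures $\mu$ on $X$ such that $\mu(\LL F)=0$ for all continuous cylinder functions $F$. This set is compact, convex and translation invariant. Put
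\[
g^*=\max_{\mu\in\mathcal I}\mu\big(g(\eta(0))\big).
\]
By Dynkin's formula, any limit of the time-averaged laws as $S,N\to\infty$ belongs to $\mathcal I$, whatever the initial configurations. It therefore suffices to prove that $g^*\le1$. Suppose that $g^*>1$, and let $\mu$ be a maximiser.

We first show that $\mu\{\eta(0)=\infty\}=0$. Let $\chi_n=(1-\eta(0)/n)_+$. Then $\LL(\chi_nF)-\chi_n\LL F=O(1/n)$ uniformly, and $\chi_n\to\1\{\eta(0)<\infty\}$. So $\mu$ conditioned on $\{\eta(0)<\infty\}$ belongs to $\mathcal I$, provided this event has positive probability. With $\beta=\mu\{\eta(0)=\infty\}$ we get $g^*\le\beta+(1-\beta)g^*$, and so $\beta=0$.

Next, apply $\mu(\LL F)=0$ to $F=\eta(0)\wedge n$ and let $n\to\infty$. Since $\eta(0)$ is almost surely finite,
\[
\sum_{y\sim0}\mu\big(g(\eta(y))\big)=2d\,\mu\big(g(\eta(0))\big)=2d\,g^*.
\]
Each summand is at most $g^*$, so all of them equal $g^*$. The set of maximisers is therefore invariant under translations. It is also compact and convex, so averaging over large cubes produces a translation invariant maximiser. By the previous paragraph, this maximiser is carried by $\Z_+^{\Z^d}$. Lemma~\ref{Stat} with $r\equiv0$ now gives $g^*=\E\ph\le1$, a contradiction.
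\end{proof}

\subsection{Comparison with the lattice equation}
We prove Theorem~\ref{Comp}. Take any sequence $N\to\infty$, configurations $\eta^N$ with $\ls\eta^N,1\rs\le K$, and times $t_N\le T$. Write $\rho=\rho^{\eta^N}$.

\paragraph{Step 1: the $H^{-1}$ inequality.} Let $\Gamma$ solve $-N^{-2}\Delta_N\Gamma=\delta_0-N^{-d}$. Then
\[
\sum_{y\sim x}\|\delta_y-\delta_x\|_{-1}^2=2N^{-d-2}\sum_{y\sim0}(\Gamma(0)-\Gamma(y))=2N^{-d-2}(1-N^{-d}).
\]
The drift of $\eta_t$ is $\Delta_Ng(\eta_t)$, and therefore
\[
\frac{\mathrm d}{\mathrm dt}\E\|\eta_t-\rho_t\|_{-1}^2=-2\E\ls\eta_t-\rho_t,g(\eta_t)-\Phi(\rho_t)\rs+2(1-N^{-d})\E\ls g(\eta_t),1\rs.
\]
Define a measure of total mass $t_N$ on pairs $(r,\eta)$ by
\[
P_N=\int_0^{t_N}N^{-d}\sum_x\mathrm{Law}(\tau_x\rho_t,\tau_x\eta_t)\df t.
\]
Write $r_0=r(0)$ and $k=\eta(0)$, and put $h=(k-r_0)(g(k)-\Phi(r_0))-g(k)$. Since $\eta_0=\rho_0$,
\begin{equation}\label{Hm}
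0\le\E\|\eta_{t_N}-\rho_{t_N}\|^2_{-1}\le-2P_N(h).
\end{equation}

\paragraph{Step 2: the local limit.} The measures $P_N$ are translation invariant, and $P_N(r_0),P_N(k)\le KT$. They are therefore tight. Pass to a subsequence with limit $P$. Then $P(r_0),P(k)\le KT$.

Let $\chi$ be a smooth compactly supported function of finitely many coordinates of $r$, and let $F$ be a bounded cylinder function of $\eta$. Differentiating $\chi(\tau_x\rho_t)\,\E F(\tau_x\eta_t)$ in time gives
\[
N^2|P_N(\chi\,\LL F)|\le C+C\int_0^T\ls|\Delta_N\s_t|,1\rs\df t\le C+C'N\int_0^T\|\nabla_N\s_t\|\df t.
\]
By \eqref{En} the right-hand side is $O(N)$. Hence $P(\chi\,\LL F)=0$.

If $P\neq0$, Lemma~\ref{Stat} applies to its normalisation and provides a fugacity $\ph$. We have $R(\ph)<\infty$ almost everywhere, because $P(k)<\infty$. By \eqref{GC}, and since $\ph=\Phi(R(\ph))$,
\begin{equation}\label{Pos}
P(h)=P\big[(R(\ph)-r_0)(\ph-\Phi(r_0))\big]\geq L^{-1}P\big[(\ph-\Phi(r_0))^2\big].
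\end{equation}
If $P=0$, then $P(h)=0$ trivially.

\paragraph{Step 3: lower semicontinuity.} We claim that $\liminf_NP_N(h)\geq P(h)$. Expand
\[
h=k(1-\Phi(r_0))+r_0(1-g(k))-k(1-g(k))-r_0(1-\Phi(r_0))-g(k).
\]
The first term is nonnegative. The third and fourth are sublinear, because $g$ and $\Phi$ tend to $1$. Hence the continuous function
\[
h_M:=h-(r_0-M)_+(1-g(k))
\]
satisfies $h_M\geq-C_{M,\delta}-\delta(k+r_0)$ for every $\delta>0$. The first moment bounds then give $\liminf_NP_N(h_M)\geq P(h_M)$. Also, $P(h_M)\to P(h)$ as $M\to\infty$, by dominated convergence.

It remains to bound
\[
P_N(h-h_M)=\int_0^{t_N}\ls(\rho_t-M)_+,1-\E g(\eta_t)\rs\df t
\]
from below. Fix $\ee>0$, take $S$ from Proposition~\ref{MP}, and let $M>2dS$. On an interval $I=[s,s+S/N^2]$ we have $|\rho_t-\rho_s|\le2dS$. Therefore
\[
|(\rho_t-M)_+-(\rho_s-M)_+|\le2dS\,\1\{\rho_s>M-2dS\}.
\]
The function $\rho_s$ is deterministic. By the Markov property and Proposition~\ref{MP}, the integral of $1-\E g(\eta_t(x))$ over $I$ is at least $-\ee|I|$ for every $x$. So, by Markov's inequality,
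\[
\int_I\ls(\rho_t-M)_+,1-\E g(\eta_t)\rs\df t\geq-|I|K\Big(\ee+\frac{CS}{M-2dS}\Big).
\]
Split $[0,t_N]$ into such intervals and a remainder, which contributes $O(N^{-2})$. Letting $N\to\infty$, then $M\to\infty$, and then $\ee\to0$ proves the claim.

\paragraph{Step 4: conclusion.} By \eqref{Hm}, \eqref{Pos} and Step 3, we have $P_N(h)\to0$ and $\ph=\Phi(r_0)$ $P$-almost everywhere. Since the sequences were arbitrary, \eqref{C1} follows.

For \eqref{C2}, fix $\ell$, take $t_N=T$, and choose $\eta^N$ along which the upper limit in $N$ is attained. The integrand is a bounded continuous function of $(r,\eta)$. The upper limit is therefore its integral under some $P$ as above. Under $P$, given $r$, the law of $\eta$ is $\nu_{\Phi(r_0)}$.

For $r_0\le A$, the one-site marginals are stochastically dominated by $\nu_{\Phi(A)}$, which has finite mean. So the laws of large numbers for $\Psi^\ell$ and $\eta^\ell(0)$ hold uniformly on $\{r_0\le A\}$. Moreover, $P\{r_0>A\}\le KT/A$. Letting $\ell\to\infty$ and then $A\to\infty$ completes the proof. \qed

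\subsection{Uniqueness for the hydrodynamic equation}
\begin{prop}\label{Uniq}
For admissible $\q$, problem $(\mathrm P_\q)$ has at most one solution.
\end{prop}
\begin{proof}
Take two solutions, and distinguish the second by a prime. Put $v=1-\s$, $v'=1-\s'$ and $z=w-w'$. The measure $\pi_t-\pi_t'=-\Delta z_t$ is diffuse by (A3). Test this identity with mollifications of the bounded function $v_t-v'_t$, and use (A1). For almost every $t$ we obtain
\[
\frac{\mathrm d}{\mathrm dt}\frac12\|\nabla z_t\|_{L^2}^2=\int(v_t^*-v_t'^*)\df(\pi_t-\pi_t').
\]
We now insert \eqref{P2}. The fluid parts contribute at most $-L^{-1}\|\s_t-\s_t'\|_{L^2}^2$. The measures $m_t$ and $m_t'$ contribute $-\int v_t'^*\df m_t-\int v_t^*\df m'_t\le0$. The trapped parts contribute
\[
-\int_{\T^d\times(0,\infty)}(v_t^*-v_t'^*)\,\frac{\zeta_t}s\,\q(\mathrm du,\mathrm ds),\qquad\zeta_t:=w_t^*\wedge s-w_t'^*\wedge s.
\]

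By admissibility and (A4), for $\q$-almost every $(u,s)$ with $0<s<\infty$ we have $\pd_tw^*=v^*$ and $\pd_tw'^*=v'^*$. At such points,
\[
\zeta\,(v^*-v'^*-\pd_t\zeta)=\zeta\,\big(v^*\1\{w^*\geq s\}-v'^*\1\{w'^*\geq s\}\big)\geq0,
\]
because $\zeta\geq0$ when $w^*\geq s$, and $\zeta\le0$ when $w'^*\geq s$. Hence $\int_0^T(v^*-v'^*)\zeta\df t\geq\zeta_T^2/2\geq0$. Fubini's theorem applies, since $|\zeta|\le s$. We conclude that
\[
\frac12\|\nabla z_T\|_{L^2}^2+\frac1L\int_0^T\|\s_t-\s_t'\|_{L^2}^2\df t\le0.
\]
Thus $\s=\s'$, and then $\pi=\pi'$ by \eqref{P1}.
\end{proof}

\subsection{The limit of the lattice equation}
\begin{prop}\label{Det}
Let the deterministic configurations $\eta^N$ have depth profile $\q$. Let $\rho^N=\rho^{\eta^N}$ and $\s^N=\Phi(\rho^N)$. Then $(\mathrm P_\q)$ has a solution $(\pi,\s)$. We have $\rho^N_t\to\pi_t$ weakly, uniformly in $t\le T$, and $\s^N\to\s$ in $L^2([0,T]\times\T^d)$. Moreover, $\kappa[w_t]+m_t\le\mu_0$, and $m_t$ is carried by $\{w_t^*=0\}$.
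\end{prop}
\begin{proof}
By Proposition~\ref{Uniq}, it suffices to find, within any subsequence, a further subsequence converging to a solution with these properties. Let $K$ bound the masses. We may assume the conclusions of Proposition~\ref{Exist}; in particular, $\q$ is admissible.

By \eqref{En} and the Arzel\`a--Ascoli theorem, we may also assume that $\s_t^N\to\s_t$ in $L^2$ for every $t>0$, with $\s\in L^2(0,T;H^1)$. Then $w_t^N\to w_t$ in $L^2$ and $\rho_t^N\to\pi_t:=\mu_0-\Delta w_t$ weakly, both uniformly in $t$. It remains to prove \eqref{P2}. We fix $t>0$ and drop it from the notation until the last step.

\paragraph{The condensate.} Let $M<\rho_c$ and $e^N=(\rho^N-M)_+$. Since $\rho^N\wedge M=R(\s^N\wedge\Phi(M))$, the functions $e^N$ converge weakly to
\[
\cc^M:=\pi-(R(\s)\wedge M)\df u\geq0.
\]
As $M\uparrow\rho_c$, we have $\ee_M\to0$ and $\cc^M\downarrow\cc:=\pi-R(\s)\df u\geq0$. The first inequality in \eqref{Kato} gives $\cc\le\mu_0$. By (A3), the measures $\cc^M-\mu_0$ and $\cc-\mu_0$ are diffuse.

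Fix $\lambda\in\N$ and a rational $a>0$. Put $\rr^N=\rr_{\lambda,a}$ and $z^N=a-y_{\lambda,a}\in[0,a]$. Then $z^N\to z_\lambda:=a-\bar y_{\lambda,a}$ in $L^2$, and
\begin{equation}\label{Diff}
\rho^N-\rr^N=\Delta_N(z^N-w^N)+\lambda y_{\lambda,a}.
\end{equation}

\paragraph{Upper bound.} For $\delta>0$ we claim that
\[
e^N-\rr^N\le\Delta_N\big[(z^N+\delta-w^N)_+\big]+\lambda a\,\1\{w^N\le a+\delta\}+\delta^{-1}e^Nw^N.
\]
Where $w^N\le z^N+\delta$, this follows from $e^N\le\rho^N$, \eqref{Diff} and \eqref{DK}. Elsewhere $w^N>\delta$, so $e^N\le\delta^{-1}e^Nw^N$, and the Laplacian is nonnegative by \eqref{DK}.

By \eqref{Kato}, the last term has total mass at most $2Kt\ee_M/\delta$. Letting $N\to\infty$ and then $M\uparrow\rho_c$, we obtain, in the sense of distributions,
\[
\cc-\kappa_{\lambda,a}\le\Delta\big[(z_\lambda+\delta-w)_+\big]+\lambda a\,\1\{w\le a+\delta\}.
\]
The left-hand side is diffuse. Lemma~\ref{Loc} with $\phi=(w-a-\delta)_+$ gives $\cc\le\kappa_{\lambda,a}$ on $\{w^*>a+\delta\}$. Letting $\delta\downarrow0$ and $\lambda\uparrow\infty$,
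\begin{equation}\label{Up}
\cc\le\kappa_a\quad\text{on }\{w^*>a\}.
\end{equation}

\paragraph{Lower bound.} Similarly,
\[
\rr^N-e^N\le\Delta_N\big[(w^N-z^N)_+\big]+M\,\1\{w^N\geq z^N\}.
\]
Where $w^N\geq z^N$, this follows from $e^N\geq\rho^N-M$, \eqref{Diff} and \eqref{DK}. Elsewhere $z^N>0$, so $\rr^N=0$ by Lemma~\ref{ObsL}(a). In the limit,
\[
\kappa_{\lambda,a}-\cc^M\le\Delta\big[(w-z_\lambda)_+\big]+M\,\1\{w\geq z_\lambda\}.
\]
Lemma~\ref{Loc} with $\phi=(z_\lambda-w)_+$ gives $\kappa_a\le\kappa_{\lambda,a}\le\cc^M$ on $\{w^*<z_\lambda^*\}$. Let $M\uparrow\rho_c$, and take the union of these sets over $\lambda$. By Proposition~\ref{Exist}, $\sup_\lambda z^*_\lambda=a$ outside a polar set. On polar sets, $\cc$ and $\kappa_a$ both agree with $\mu_0$. Hence
\begin{equation}\label{Low}
\cc\geq\kappa_a\quad\text{on }\{w^*<a\}.
\end{equation}

\paragraph{Identification.} Write $\cc=\beta\mu_0$. Inequalities \eqref{Up} and \eqref{Low} hold for all rational $a>0$, and $\theta(u,\cdot)$ is continuous. So, $\mu_0$-almost everywhere,
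\[
\beta=\theta(\cdot,w^*)\ \text{ on }\{w^*>0\},\qquad\beta\geq\theta(\cdot,0)\ \text{ on }\{w^*=0\}.
\]
Thus $m_t:=\cc_t-\kappa[w_t]$ is nonnegative and is carried by $\{w_t^*=0\}$. It is diffuse, since both terms agree with $\mu_0$ on polar sets. It is therefore dominated by the diffuse part $\mu_0^{\rm dif}$ of $\mu_0$.

By (A4), for $\mu_0^{\rm dif}$-almost every $u$ we have $\s^*_t(u)=1$ for almost every $t$ such that $w_t^*(u)=0$. By Fubini's theorem, $\s_t^*=1$ holds $m_t$-a.e.\ for almost every $t$. This proves \eqref{P2}.
\end{proof}

\subsection{The hydrodynamic limit}
\begin{proof}[Proof of Theorem~\ref{HL}(b)]
We first pass from random to deterministic initial data. Let $B^N$ be sets of configurations with $\mu_0^N(B^N)\geq c>0$ along a subsequence. We claim that along a further subsequence there are $\eta^N\in B^N$ with depth profile $\q$.

Enumerate as $(G_i,a_i)$ all pairs consisting of an element of a countable dense subset of $C(\T^d)$ containing $1$, and a positive rational. Let $D_j^N$ be the event that, for some $i\le j$,
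\[
|\ls G_i,\eta\rs-\mu_0(G_i)|+|\ls G_i,\rr_{\lambda_j,a_i}\rs-\kappa_{a_i}(G_i)|>1/j.
\]
Choose $\lambda_j\uparrow\infty$ so that $\limsup_N\mu_0^N(D_j^N)<c2^{-j}$. For each $J$ and all large $N$ in the subsequence, the set $B^N\setminus(D_1^N\cup\dots\cup D^N_J)$ is nonempty. Make a diagonal choice from these sets and apply Proposition~\ref{Exist}. The limits $\kappa_{\lambda,a}$ decrease in $\lambda$, and along $\lambda_j$ they tend to the measure $\kappa_a$ of $\q$. This proves the claim.

Taking $B^N$ to be the whole space, Propositions~\ref{Exist}, \ref{Uniq} and~\ref{Det} give the admissibility of $\q$ and the assertions on $(\mathrm P_\q)$. Next, take $B^N$ to be the set of $\eta$ for which $(\rho^\eta,\Phi(\rho^\eta))$ is at distance more than $\delta$ from $(\pi,\s)$. The claim and Proposition~\ref{Det} show that $\mu_0^N(B^N)\to0$. So the convergence in Proposition~\ref{Det} holds in $\mu_0^N$-probability.

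Put $K=\mu_0(\T^d)+1$. Then $\ls\eta_0,1\rs\le K$ with probability tending to one. For smooth $G$ we have $|\ls G,\eta_t-\rho_t\rs|\le\|\nabla_NG\|\,\|\eta_t-\rho_t\|_{-1}$. By \eqref{C1}, $\ls G,\eta_t\rs\to\pi_t(G)$ in probability for each $t$.

The process $\ls G,\eta_t\rs$ has bounded drift $\ls\Delta_NG,g(\eta_t)\rs$, and its martingale part has quadratic variation $O(N^{-d})$. Doob's inequality makes the convergence uniform in $t\le T$. Approximation gives \eqref{HL1} for continuous $G$.

The maps $\ph\mapsto\nu_\ph(\Psi)$, for bounded $\Psi$, and $\ph\mapsto R(\ph)$ are continuous on $\{R<\infty\}$. This set contains all values of $\Phi$ and almost all values of $\s$. Hence \eqref{HL2} for bounded $\Psi$ follows from \eqref{C2} and the convergence of $\Phi(\rho^\eta)$ to $\s$. For sublinear $\Psi$, the unbounded remainder contributes at most $2\delta|J|KT$, where $\delta$ is arbitrary.
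\end{proof}

\begin{proof}[Proof of Theorem~\ref{Filt}]
The profile was computed in Section~\ref{Compute}. For $\q=\mu_0\otimes\delta_0$ we have $\kappa[w]=0$. Admissibility says that $\mu_0$ is diffuse, and then (A3) shows that any $\pi_t$ satisfying \eqref{P1} is diffuse.

Condition \eqref{P2} is therefore equivalent to the following two conditions: $\s_t=\Phi(\pi_t^{ac})$, and $\s_t^*=1$ holds $\pi_t^\perp$-a.e. Indeed, one takes $m_t=(\pi_t^{ac}-\rho_c)_+\df u+\pi_t^\perp$. The theorem now follows from Theorem~\ref{HL}; the last assertion follows from $m_t\le\mu_0$.
\end{proof}

\subsection{On the replacement lemma}
\begin{proof}[Proof of Theorem~\ref{Repl}]
The identity $\s=\Phi(\pi^{ac})$ holds if and only if $(1-\s)(\pi^{ac}-R(\s))=0$ almost everywhere. Since $(1-\s_t)m_t^{ac}=0$, formula \eqref{P2} gives, for almost every $u$,
\[
\int_0^T(1-\s_t)\big(\pi_t^{ac}-R(\s_t)\big)(u)\df t=\mu_0^{ac}(u)\int_0^{w_T(u)}\theta(u,a)\df a.
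\]
The integrand on the left is nonnegative. The function $\theta(u,\cdot)$ is continuous and nonincreasing. So the right-hand side vanishes exactly when $w_T(u)=0$ or $\kappa_0^{ac}(u)=\mu_0^{ac}(u)\theta(u,0)=0$. This proves the first assertion.

Now suppose that $\mu_0(\T^d)<r<\rho_c$. Since $\int R(\s_t)\df u\le\mu_0(\T^d)$, Markov's inequality gives
\[
\int(1-\s_t)\df u\geq c:=(1-\Phi(r))\big(1-\mu_0(\T^d)/r\big)>0.
\]
Thus $\int w_T\df u\geq cT$. On the other hand, $\|\nabla w_T\|^2_{L^2}\le KT$ by \eqref{En}. By Poincar\'e's inequality, the set $\{w_T=0\}$ has Lebesgue measure $O(1/T)$. The second assertion follows from the first.
\end{proof}

\appendix
\section{Potential theoretic prerequisites}
Let $(\iota_n)$ be standard smooth mollifiers, and put $f^*=\limsup_nf*\iota_n$. Polar sets are Lebesgue null, and countable unions of polar sets are polar. By removing a polar set of maximal measure, one splits any finite measure into a diffuse part and a part carried by a polar set. We use the following facts. For (A1) and (A2) see \cite[Sections 6.2 and 2.3]{AH}; in dimension one they follow from $H^1\subset C(\T)$.

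\begin{itemize}
\item[(A1)] If $f\in H^1$, every point outside a polar set is a Lebesgue point of $f$. At such points $f*\iota_n\to f^*$. In particular, up to polar sets, $f\mapsto f^*$ commutes with sums, with composition by Lipschitz functions, and with multiplication by smooth functions.
\item[(A2)] If $f_n\to f$ in $H^1$, then along a subsequence $f_n^*\to f^*$ outside a polar set.
\item[(A3)] A finite signed measure $\gamma\in H^{-1}$ is diffuse. Indeed, for a compact polar set $A$ there are smooth $\chi_n\colon\T^d\to[0,1]$ with $\chi_n\to\1_A$ pointwise and $\chi_n\to0$ in $H^1$. So $\gamma(A)=0$, and inner regularity extends this to all polar sets.
\item[(A4)] Let $v\in L^2(0,T;H^1)$ be bounded, let $w_t=\int_0^tv_r\df r$, and let $\mu$ be a finite diffuse measure. Then, for $\mu$-almost every $u$, we have $w_t^*(u)=\int_0^tv^*_r(u)\df r$ for all $t$. This follows from (A1), Fubini's theorem and bounded convergence.
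\end{itemize}

\begin{lemma}\label{Loc}
Let $\gamma$ be a finite diffuse signed measure, and suppose that $\gamma\le\Delta f+h$ in the sense of distributions, with $f\in H^1$ and $h\in L^\infty$. Let $0\le\phi\in H^1\cap L^\infty$ be such that $f=h=0$ almost everywhere on $\{\phi>0\}$. Then $\gamma\le0$ on $\{\phi^*>0\}$.
\end{lemma}
\begin{proof}
Let $\psi\geq0$ be smooth. Test the inequality with $(\psi\phi)*\iota_n$ and let $n\to\infty$. By (A1),
\[
\int\psi\phi^*\df\gamma\le-\int\nabla f\cdot\nabla(\psi\phi)\df u+\int h\psi\phi\df u.
\]
The right-hand side is zero, because the gradient of an $H^1$ function vanishes almost everywhere on its zero set. Hence the measure $\phi^*\gamma$ is nonpositive.
\end{proof}

\end{document}
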